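\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,palatino}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{dfn}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remk}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\bv}{\mathbf v}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\res}{\mathbin{\llcorner}}
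\newcommand{\dBL}{d_{BL}}
\newcommand{\sd}{\mathsf d}
\newcommand{\sH}{\mathsf H}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1:}}
\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Err}{Err}

\title{Approximate mean curvature flows of a generic hypersurface,\\ and their rate of convergence through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Varifolds; approximate mean curvature flow; level set flow; Allen--Cahn equation; stability.}

\begin{document}

\begin{abstract}
The approximate mean curvature flows of Buet, Leonardi, Masnou and Sagueni move a varifold by Brakke's smoothed mean curvature, without any desingularization step. We prove that, in every dimension and starting from almost every level set of a smooth function, they converge as varifolds through all singularities to the unit density level set flow. No rectifiability assumption and no extraction are needed, and the convergence has a rate: a power of $1/|\log\e|$ for the original flows, and a power of $\e$ after a change in one regularization constant. This follows from a H\"older stability estimate for generic mean curvature flow which holds past singularities and is not tied to a particular scheme. The same estimate gives an algebraic rate of convergence for the energy of the Allen--Cahn equation past singularities. The main tool is a monotone integral that compares the inscribed curvature with a positive Jacobi field.
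\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M_0$ be a smooth closed embedded hypersurface of $\R^n$, $n\ge2$. The mean curvature flow starting from $M_0$ is the family of hypersurfaces $(M_t)$ whose velocity is the mean curvature vector. While it is smooth, it dissipates area according to
\begin{equation}\label{eq:dissipation}
 \cH^{n-1}(M_t)+\int_0^t\int_{M_\tau}H^2\,d\cH^{n-1}d\tau=\cH^{n-1}(M_0).
\end{equation}
Singularities appear in finite time, and in general they are not classified. Three classical constructions continue the flow beyond them:
\begin{itemize}
\item The level set method \cite{es1,cgg}, which moves all level sets of a function at once. Almost every level set is a unit density Brakke flow \cite{es4} and a BV solution \cite{ul};
\item The Allen--Cahn equation, whose phases converge to the level set flow \cite{ess} and whose energy measures converge, up to extraction, to a Brakke flow \cite{ilm93};
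\item The varifold schemes of Brakke \cite{brakke} and of Kim \& Tonegawa \cite{kt}, which alternate a motion by smoothed mean curvature with a desingularization step.
\end{itemize}

\medskip
This work starts from a construction of Buet, Leonardi, Masnou and Sagueni \cite{blms}. They drop the desingularization step and move a varifold $V$ with the velocity
\begin{equation}\label{eq:h}
 h=\Phi_\e*\tilde h,\qquad \tilde h=-\frac{\Phi_\e*\delta V}{\Phi_\e*\|V\|+\vs},
\end{equation}
where $\Phi_\e$ is a truncated Gaussian of width $\e$ and $\vs=\e$. The resulting flow $V_\e(t)$ is unique and stable, and it is defined for point clouds as well as for surfaces. Its limit as $\e\to0$ is less well understood. It is shown in \cite[Theorem 5.6]{blms} that a subsequence of $dt\otimes V_\e(t)$ converges, and that the limit is a spacetime Brakke flow \emph{if} it is rectifiable. Sagueni \cite{sag} proved nontriviality and an avoidance principle in codimension one. These results do not give the rectifiability, the multiplicity or the uniqueness of the limit past singularities, nor a rate.

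We answer these questions for generic hypersurfaces. Let $f\in C_c^\infty(\R^n)$, let $u$ solve the level set equation with $u(\cdot,0)=f$, and set $\Omega^s_t=\{u(\cdot,t)>s\}$. We write $\bv(\Omega)$ for the unit density varifold of the reduced boundary of $\Omega$, and $\dBL$ for the bounded Lipschitz distance. Below, $I\subset(0,\infty)$ is a compact interval of regular values of $f$, $T>0$ is arbitrary, and $\gamma>0$ depends only on $n$.

\begin{theo}[Convergence through singularities]\label{thm:main}
Let $\exp(-\e^{-1/4})\le\vs\le\e$ and $\ell=|\log\vs|$. Let $V^s_\e(t)$ be the approximate mean curvature flow with velocity \eqref{eq:h} starting from $\bv(\Omega_0^s)$. For $\e$ small enough,
\begin{enumerate}[label=(\roman*)]
\item $\displaystyle\int_I\dBL\big(V^s_\e(t),\bv(\Omega^s_t)\big)\,ds\le C\ell^{-\gamma}$ for every $t\in[\ell^{-\gamma},T]$;
\item $\displaystyle\int_0^T\dBL\big(V^s_\e(t),\bv(\Omega^s_t)\big)\,dt\le C_s\ell^{-\gamma}$ for almost every $s\in I$.
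\end{enumerate}
The constants and the exceptional set do not depend on $\e$ or $\vs$.
\end{theo}

For $\vs=\e$ these are the flows of \cite{blms}. Thus, for almost every $s$, the whole family converges, the limit is rectifiable with multiplicity one, and the error is $O(|\log\e|^{-\gamma})$. For $\vs=\exp(-\e^{-1/4})$ the error is $O(\e^{\gamma/4})$. The theorem applies in particular to almost every hypersurface parallel and close to a given $M_0$. It also gives convergence of the fully discrete point cloud scheme (Corollary~\ref{cor:cloud}).

The proof rests on a stability estimate, Theorem~\ref{thm:stab}. Suppose that an evolution satisfies the energy inequality up to an error $\eta$ and stays, up to mass $\eta$, in the region $\{|u-s|<\eta\}$. Then, on average over $s$, it is within a power of $\eta$ of $\bv(\Omega_t^s)$. The evolution need not be rectifiable and need not satisfy any density bound. As a second application, let $\cW(\varphi)=18\varphi^2(1-\varphi)^2$, and let $\varphi$ solve
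\begin{equation}\label{eq:AC}
 \partial_t\varphi=\Delta\varphi-\e^{-2}\cW'(\varphi),\qquad \varphi(\cdot,0)=\big(1+e^{-6\sd_s/\e}\big)^{-1},
\end{equation}
where $\sd_s$ is the signed distance to $\partial\Omega_0^s$, positive inside.

\begin{theo}[Rate for the Allen--Cahn energy]\label{thm:AC}
Let $\mu^s_\e(t)=\big(\frac\e2|\nabla\varphi|^2+\frac1\e\cW(\varphi)\big)dx$. Then (i) and (ii) hold with $\dBL\big(\mu^s_\e(t),\cH^{n-1}\res\partial^*\Omega^s_t\big)$ as the integrand and $\e^\gamma$ in place of $\ell^{-\gamma}$.
\end{theo}

Quantitative weak--strong stability is known while the flow is smooth, by the relative entropy method \cite{fhls,fls}, and beyond shrinking circles in the plane \cite{fhmm}. We know of no earlier rate for the convergence of varifolds or of energies past general singularities.

\medskip
The strategy is the energy--dissipation argument for gradient flows, as in \cite{ss}: an evolution that dissipates at least as much as the true flow has no area left for hidden sheets. We can compare dissipations only where the level set is smooth. The difficulty is therefore to show that the part of \eqref{eq:dissipation} spent at scales below $\lambda$ is at most a power of $\lambda$. For mean convex flows, the absence of a defect in \eqref{eq:dissipation} is due to Metzger and Schulze \cite{ms}. To get a rate without mean convexity, we use the positive Jacobi field $w=1/|\nabla u|$ in the role usually played by $H$. This field also appears in the recent work of Colding and Minicozzi \cite{cm}. We prove that
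\[
 \int(\Lambda/w)^p\,w^\alpha
\]
is nonincreasing for $p$ large and $\alpha>0$ small, where $\Lambda$ measures both the curvature and the inverse distance between sheets. The proof combines the two-point method of Andrews \cite{and,alm}, Brendle's gradient term \cite{bre}, and Huisken's use of Simons' identity \cite{hui84}. It needs one more ingredient, a modified diffusion in the two-point argument, which produces a gain where two sheets are close.

\medskip
Our results have limits. They concern codimension one, whereas the construction of \cite{blms} works in any codimension. They say nothing about exceptional levels, at which the flow may fatten \cite{iw}. The exponent $\gamma$ is small and certainly not optimal.

\medskip
The paper is organized as follows:
\begin{enumerate}[nosep]
\item Section~\ref{sec:prelim} fixes the notations and describes the flows under study.
\item In Section~\ref{sec:mono} we prove the monotonicity of the curvature integral.
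\item In Section~\ref{sec:reg} we deduce that almost all the dissipation of the level set flow takes place at regular points, with a rate.
\item In Section~\ref{sec:approx} we define approximate solutions and show that both schemes produce them.
\item Section~\ref{sec:stab} contains the stability estimate and the proofs of the two theorems above.
\item The appendix contains the two-point computation.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
\begin{itemize}
\item $|E|$ is the Lebesgue measure and $P(E)$ the perimeter of $E\subset\R^n$, and $B_r=B_r(0)$.
\item Hyperplanes are identified with their orthogonal projections, and $\cS$ is the convex hull of these projections and the identity. Thus a symmetric matrix $S$ is in $\cS$ if and only if $I_n-S\ge0$ and $\tr(I_n-S)\le1$.
\item Varifolds are $(n-1)$-dimensional. The first variation and the weighted first variation are
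\[
 \delta V(X)=\int S:\nabla X\,dV,\qquad \delta(V,\phi)(X)=\int(\phi\,S:\nabla X+\nabla\phi\cdot X)\,dV.
\]
\item If $\psi\in BV(\R^n)$ and $\nabla\psi=\nu|\nabla\psi|$, then $\bv(\psi)=|\nabla\psi|\otimes\delta_{\nu^\perp}$. We set $\bv(E)=\bv(\one_E)$.
\item $\dBL(\mu,\mu')$ is the supremum of $|\mu(\phi)-\mu'(\phi)|$ over $1$-Lipschitz functions with $|\phi|\le1$.
\item A hypersurface $\Gamma$ is \emph{flat at scale $r$ around $x\in\Gamma$} if in $B_r(x)$ it coincides with the graph over $T_x\Gamma$ of a function $g$ with $|\nabla^jg|\le10^{-2}r^{1-j}$ for $1\le j\le5$. Its signed distance function $\sd$ then satisfies $|\nabla^j\sd|\le Cr^{1-j}$ in $B_{r/2}(x)$ for $1\le j\le 4$.
\item Constants $c,C>0$ may change from line to line. They depend only on $n$ in Section~\ref{sec:mono} and in the appendix, and only on $n,f,I,T$ elsewhere.
\end{itemize}

\subsection{The level set flow}
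We use the following facts from \cite{es1}. The level set equation has a unique bounded viscosity solution $u$ with initial datum $f$, and $u$ is Lipschitz in space and time. If a smooth function $\psi$ touches $u$ from above at a positive time, then at that point
\begin{equation}\label{eq:visc}
 \partial_t\psi\le\Delta\psi-\nabla^2\psi(\omega,\omega),
\end{equation}
with $\omega=\nabla\psi/|\nabla\psi|$ if $\nabla\psi\ne0$, and for some $|\omega|\le1$ otherwise. For every continuous $\Upsilon$, the function $\Upsilon\circ u$ is again a solution; this includes $-u$.

Choose an interval $[a_0,a_1]\subset(0,\infty)$ of regular values with $I\subset(a_0,a_1)$. Let $\Upsilon$ be smooth with $\Upsilon(0)=0$, such that $\Upsilon'$ is positive exactly on $(a_0,a_1)$, equals $1$ on $I$, and first increases and then decreases. From now on we replace $u$ by $\Upsilon\circ u$, which only translates the parameter $s\in I$. Then:
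\begin{itemize}
\item $0\le u\le s_*:=\Upsilon(a_1)$, the initial datum is $u_0=\Upsilon\circ f$, and $I$ is a compact subset of $(0,s_*)$;
\item the hypersurfaces $\partial\Omega_0^s$, $0<s<s_*$, belong to a compact family of smooth embedded hypersurfaces;
\item after increasing $T$, the function $u$ is supported in $B_R\times[0,T)$ for some $R$.
\end{itemize}
We let $L\ge1$ be a Lipschitz constant of $u$.

\begin{lemma}\label{lem:comp}
For $a>0$, every connected component of $\{u>a\}$ or of $\{u<a\}$ in $\R^n\times[0,T]$ meets $\{t=0\}$.
\end{lemma}
\begin{proof}
The component of $\{u<a\}$ containing the complement of $B_R\times[0,T)$ does. Every other component is bounded and stays away from $t=T$. If such a component of $\{u>a\}$ missed $\{t=0\}$, then $u-\theta t$ would have an interior maximum in it for small $\theta>0$, contradicting \eqref{eq:visc}. For $\{u<a\}$ use $-u$.
\end{proof}

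\subsection{Approximate mean curvature flows}
As in \cite{kt,blms}, the kernel $\Phi=\Phi_\e$ is the Gaussian $(2\pi\e^2)^{-n/2}e^{-|z|^2/2\e^2}$, multiplied by a fixed radial cutoff supported in $\overline B_1$ and equal to $1$ on $B_{1/2}$, and normalized to have integral $1$. Given a varifold $V$, put
\[
 J(y)=\int S\nabla\Phi(x-y)\,dV(x,S),\qquad \rho=\Phi*\|V\|+\vs .
\]
Then $\tilde h=-J/\rho$ in \eqref{eq:h}, and $\int J\cdot X\,dy=\delta V(\Phi*X)$.

For a smooth closed hypersurface $M=\partial\Omega$, consider the equation $\partial_tF=h\circ F$, with $h$ computed from the varifold of the immersion $F$, and $F_0=\mathrm{id}$. This is an ordinary differential equation with locally Lipschitz right-hand side on the open set of $C^1$ immersions of $M$. Its solution $V(t)$ satisfies
\begin{equation}\label{eq:massid}
 \frac d{dt}\|V(t)\|(\phi)=\|V(t)\|(\partial_t\phi)+\delta(V(t),\phi)(h),\qquad \delta V(h)=-\int\rho|\tilde h|^2dy .
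\end{equation}
So the mass decreases, all derivatives of $h$ stay bounded for fixed $\e$ and $\vs$, and the solution is global. Moreover $V(t)=\bv(E_t)$, where $E_t$ is the image of $\Omega$ under the flow of $h$. When $\vs=\e$, the time-discrete flows of \cite{blms} are the Euler scheme for this equation. Hence $V(t)$ is the approximate mean curvature flow of \cite[Theorem 4.1]{blms}.

\section{A monotone curvature integral}\label{sec:mono}

In this section $G_t\subset\R^{n+1}$ is a smooth mean curvature flow of periodic entire graphs over $\R^n$, none of which is a hyperplane. Integrals are taken over one period, and $\partial_t$ is the derivative along normal trajectories. We denote by $N$ the unit normal, by $A$ the second fundamental form, and by $H=\tr A$, with signs such that the velocity is $HN$. In orthonormal frames \cite{hui84},
\begin{equation}\label{eq:simons}
 \partial_tA=\Delta A+|A|^2A,\qquad \nabla^2H=\Delta A+|A|^2A-HA^2 .
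\end{equation}
The two inscribed curvatures are
\[
 k_\pm(X,t)=\sup_{Y\in G_t\setminus\{X\}}\ \pm\frac{2\langle Y-X,N(X)\rangle}{|Y-X|^2}\ \ge0 .
\]
The open ball of radius $1/k_\pm$ tangent at $X$ on the side $\pm N$ does not meet $G_t$, and $\pm A\le k_\pm$. We set
\[
 \bk=(k_+,k_-,A),\qquad \Lambda=|\bk|=(k_+^2+k_-^2+|A|^2)^{1/2}.
\]
Then $0<\Lambda^2\le(n+2)\max(k_+,k_-)^2$.

In graph coordinates, write $Y$ as the point above $x+\xi$. By Taylor's formula, the quotient defining $k_\pm$ is bounded in $C^2$ as a function of $(x,t)$, uniformly in $\xi\neq0$. So $k_\pm$ are semiconvex. In particular they are Lipschitz and almost everywhere twice differentiable, and the singular part of their Hessian is nonnegative.

\begin{theo}[Monotonicity]\label{thm:mono}
There are $p_0\ge2$ and $\alpha_0\in(0,1)$, depending only on $n$, with the following property. Let $w>0$ be a smooth periodic solution of $\partial_tw=\Delta w+|A|^2w$. Let $p\ge p_0$, $0\le\alpha\le\alpha_0$ and $\Psi=(\Lambda/w)^pw^\alpha$. Then, for almost every $t$,
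\[
 \frac d{dt}\int_{G_t}\Psi\le-\alpha_0\int_{G_t}|A|^2\Psi .
\]
\end{theo}

The proof uses the next lemma, which is proved in the appendix. For $\theta=0$ it is essentially contained in \cite{alm,bre}. A positive $\theta$ lowers the reaction term in regions where another sheet is much closer than the radius of curvature.

\begin{lemma}[Evolution of the inscribed curvature]\label{lem:two}
Let $k=k_+$, and consider a point where $k$ is positive and twice differentiable. Let $\theta\in[0,1]$, with $\theta=0$ unless $|A|\le k/2$. Then
\[
 \partial_tk\le\Big(I_n+\frac{\theta A}k\Big):\nabla^2k+\Big(1-\frac\theta4\Big)|A|^2k-\frac{|\nabla k|^2}\Lambda+C\theta\,\frac{|\nabla k|^2+|\nabla A|^2}k .
\]
The same holds for $k_-$, with $-A$ in place of $A$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Set $m=p-\alpha$ and
\[
 a=\nabla\log\Lambda,\qquad b=\nabla\log w,\qquad g=\nabla\log\Psi=pa-mb,\qquad \cN=|\nabla\bk|/\Lambda .
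\]
Note that $\cN^2-|a|^2=|\nabla(\bk/\Lambda)|^2$. Let $\Theta=\{|A|\le\Lambda/16\}$.

\step1 We differentiate the integral. We have
\[
 \frac d{dt}\int\Psi=\int\Psi\Big(\frac p{\Lambda^2}\,\bk\cdot\partial_t\bk-m\frac{\partial_tw}w-H^2\Big).
\]
Choose $\chi_\pm\in[0,1]$, smooth functions of $\bk/\Lambda$, equal to $1$ on $\Theta\cap\{k_\pm\ge\Lambda/2\}$ and vanishing outside $\{k_\pm\ge\Lambda/4,\ |A|\le\Lambda/8\}$. Apply Lemma~\ref{lem:two} with $\theta=\chi_\pm/p$; points where $k_\pm=0$ do not contribute. The matrices multiplying $\nabla^2k_\pm$ are Lipschitz and nonnegative, so by semiconvexity we may integrate by parts.

The reaction terms add up to $\big(\alpha-\frac14\sum_\pm\chi_\pm k_\pm^2/\Lambda^2\big)|A|^2\Psi$. On $\Theta$ one of $k_\pm$ is at least $\Lambda/2$, so this is at most $(\alpha-\frac1{16}\one_\Theta)|A|^2\Psi$.

In the other terms containing $\theta$, the factor $p$ cancels. They are $\pm\Psi\chi_\pm\Lambda^{-2}A:\nabla^2k_\pm$ and $C\Psi\cN^2$, and they contribute at most $C\int\Psi\cN(\cN+|g|)$.

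The Laplacians contribute at most
\[
 \int\Psi\big[-p\cN^2-p(g-2a)\cdot a+m(g-b)\cdot b\big]=\int\Psi\big[-p|\nabla(\bk/\Lambda)|^2+p|a|^2-m|b|^2-|g|^2\big].
\]
There remains the good term $-p\int\Psi\Lambda^{-3}\sum_\pm k_\pm|\nabla k_\pm|^2$.

\step2 We estimate the gradient terms. Since $m\le p$,
\[
 m|b|^2=\frac{|pa-g|^2}m\ge p|a|^2-2a\cdot g .
\]
Hence $p|a|^2-m|b|^2\le2\cN|g|$. Let $k$ be the larger of $k_\pm$ at a given point, so that $k\ge c\Lambda$. From $\nabla(k/\Lambda)=\nabla k/\Lambda-(k/\Lambda)a$ we get
\[
 |\nabla(\bk/\Lambda)|^2+\Lambda^{-3}k|\nabla k|^2\ge c\big(|\nabla(\bk/\Lambda)|^2+|a|^2\big)=c\cN^2 .
\]
Therefore, if $p\ge p_0(n)$,
\begin{equation}\label{eq:step2}
 \frac d{dt}\int\Psi\le\int\Psi\Big[\alpha|A|^2-\tfrac1{16}\one_\Theta|A|^2-H^2-\cN^2-\tfrac12|g|^2\Big].
\end{equation}

\step3 We control $|A|^2$ outside $\Theta$. Contract the second identity in \eqref{eq:simons} with $\Psi\Lambda^{-2}A$ and integrate by parts:
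\[
 \int\frac\Psi{\Lambda^2}\big(|A|^4-H\tr A^3\big)\le C\int\Psi\cN(\cN+|g|).
\]
We have $|H\tr A^3|\le\frac12|A|^4+\frac12H^2\Lambda^2$, and $|A|^2\le256|A|^4/\Lambda^2$ outside $\Theta$. Thus
\[
 \int\Psi|A|^2\le C\int\Psi\big(\one_\Theta|A|^2+H^2+\cN^2+|g|^2\big).
\]
With \eqref{eq:step2}, this proves the theorem for $\alpha_0$ small.
\end{proof}

\section{Regular points and dissipation of the level set flow}\label{sec:reg}

We now apply Theorem~\ref{thm:mono} to the smooth approximations of Evans and Spruck. The outcome is Proposition~\ref{prop:reg}, which is the only result of Sections~\ref{sec:mono} and~\ref{sec:reg} used afterwards.

\subsection{Estimates for the regularized equation}
We regard $u$ as a function on a flat torus $\T$ whose fundamental cube contains $B_{R+1}$. For $\sigma\in(0,1)$, let $u^\sigma$ be the smooth periodic solution of
\[
 \partial_tu^\sigma=W\mdiv\frac{\nabla u^\sigma}W,\qquad W=\sqrt{\sigma^2+|\nabla u^\sigma|^2},\qquad u^\sigma(\cdot,0)=u_0 .
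\]
Then $W\le C$, and $u^\sigma\to u$ uniformly on $\T\times[0,T]$ as $\sigma\to0$ \cite[\S4]{es1}. The graphs $G_t=\{(x,z):\sigma z=u^\sigma(x,t)\}$ move by mean curvature, with
\[
 N=\frac{(\nabla u^\sigma,-\sigma)}W,\qquad H=-\mdiv\frac{\nabla u^\sigma}W,\qquad \sigma\,d\cH^n=W\,dx .
\]
The function $w=1/W$ is a constant multiple of the last component of $N$, so $\partial_tw=\Delta w+|A|^2w$. If $G_t$ became a hyperplane it would stay so, and the estimates below would be trivial from then on.

\begin{lemma}[Uniform estimates]\label{lem:unif}
Let $\beta=\alpha_0/(p_0+1)$. For all $\sigma\in(0,1)$ and $t\in[0,T]$:
\begin{enumerate}[label=(\alph*)]
\item $\cH^n(G_t\cap B_r(X))\le Cr^n(1+r)$ for every ball;
\item $\int_\T|H|\,dx\le C$;
\item $\Lambda\le C_0w$, with $C_0$ independent of $\sigma$ and $t$;
\item $\int_0^T\int_\T H^2W^{1-\beta}\,dx\,dt\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
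(a) At $t=0$, bound the area element by $1+|\nabla u_0|/\sigma$. Then use the coarea formula and the uniform area ratios of the level sets of $u_0$. Huisken's monotonicity formula \cite{hui90} propagates the bound for $r\le1$, and larger balls are covered by unit balls.

(b) This is an estimate of \cite{es4}. We have $\partial_tH=\mdiv(\mathcal A\nabla(WH))$ at fixed $x$, where $\mathcal A=W^{-1}(I_n-W^{-2}\nabla u^\sigma\otimes\nabla u^\sigma)$ is positive. Testing with smooth approximations of the sign of $WH$ shows that $\int|H|\,dx$ is nonincreasing.

At $t=0$ we have $\nabla u_0/W=\omega(\Upsilon'(f)|\nabla f|/\sigma)\,\nabla f/|\nabla f|$, with $\omega(x)=x/\sqrt{1+x^2}$. Hence
\[
 |H|\le C+C\sigma^{-1}|\Upsilon''(f)|\,\omega'\big(c\Upsilon'(f)/\sigma\big).
\]
The integral is bounded by the coarea formula, because $\Upsilon'$ is monotone on each of two intervals.

(c) At $t=0$, for points $X,Y\in G_0$ above $x,y$,
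\[
 |\langle Y-X,N(X)\rangle|=w\,|u_0(y)-u_0(x)-\nabla u_0(x)\cdot(y-x)|\le\tfrac12w\|\nabla^2u_0\|_\infty|Y-X|^2 .
\]
So $\Lambda\le C_0w$ initially. Apply Theorem~\ref{thm:mono} with $\alpha=0$ and let $p\to\infty$.

(d) Put $Q=\Lambda W$. Theorem~\ref{thm:mono} with $p=p_0$ and $\alpha=\alpha_0$ gives
\[
 \int_0^T\int_\T|A|^2Q^{p_0}W^{1-\alpha_0}\,dx\,dt\le C\int_\T W(\cdot,0)^{1-\alpha_0}dx\le C .
\]
Where $Q>W^\beta$, we have $H^2W^{1-\beta}\le n|A|^2Q^{p_0}W^{1-\alpha_0}$. Where $Q\le W^\beta$, we have $H^2W^{1-\beta}\le\sqrt n\,|H|QW^{-\beta}\le\sqrt n\,|H|$, and (b) applies.
\end{proof}

The next lemma is the analogue, for the field $w$, of the local curvature estimate of Haslhofer and Kleiner \cite{hk}. It uses White's regularity theorem \cite{white} in the following form. There is $\eta_0(n)>0$ such that, if all Gaussian density ratios of a smooth proper flow at scales at most $r$, centered in $B_r(X)\times(t-r^2,t]$, are at most $1+\eta_0$, then $|A|\le C/r$ in $B_{r/2}(X)\times(t-r^2/4,t]$.

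\begin{lemma}[Local regularity]\label{lem:eps}
Let $\lambda\in(0,1)$, $t\in[\lambda^2,T]$ and $X\in G_t$ with $W(X,t)\ge\lambda$. Then $G_t$ is flat at scale $c\lambda$ around $X$, and $|\nabla^iA|\le C_i\lambda^{-1-i}$ there for every $i$.
\end{lemma}
\begin{proof}
For an integer $j$, let $\tau=\lambda^2j^{-4}$ and $G=\tau^{-1/2}(G_{t-\tau}-X)$. Consider any sequence of such configurations with $j\to\infty$. We show that, along a subsequence, $\cH^n\res G$ converges to $\cH^n\res\Pi$ for a hyperplane $\Pi$ through the origin.

\step1 Let $\cG\subset G$ be the closed set corresponding to $\{w\le j/\lambda\}$. The function $(1-\lambda w/j)_+$ is a subsolution of the heat equation on the flow. The weighted monotonicity formula \cite[Chapter 4]{ecker} gives
\begin{equation}\label{eq:gauss}
 \int_\cG(4\pi)^{-n/2}e^{-|Y|^2/4}\,d\cH^n\ge1-\frac1j .
\end{equation}
By Lemma~\ref{lem:unif}(a), $\cG$ meets a fixed ball. Along a subsequence, the affine tangent planes at chosen points of $\cG$ in that ball converge to a hyperplane $\Pi$.

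By Lemma~\ref{lem:unif}(c), at each point of $\cG$ there are two tangent balls of radius $j/C_0$, one below and one above the graph $G$. A ball below is disjoint from a ball above, so $|N(Y)-N(Y')|^2\le4C_0|Y-Y'|/j$ on $\cG$. Let $\perp$ denote the component normal to $\Pi$. For every fixed $\varrho$ we obtain
\begin{equation}\label{eq:cone}
 |(Y'-Y)^\perp|\le o(1)\,|Y'-Y|\qquad\text{for }Y\in\cG\cap B_\varrho,\ Y'\in G\cap B_\varrho .
\end{equation}
Thus $\cG\cap B_\varrho$ is a graph over a subset of $\Pi$, with height and Lipschitz constant $o(1)$. Every limit of $\cH^n\res\cG$ is therefore at most $\cH^n\res\Pi$. By \eqref{eq:gauss} and Lemma~\ref{lem:unif}(a), equality holds and $0\in\Pi$.

\step2 We show that $\cH^n((G\setminus\cG)\cap B_\varrho)\to0$. Let $\pi$ be the projection on $\Pi$ and $Z=\pi(\cG\cap\overline B_{4\varrho})$. By Step 1, $\cH^n(\Pi\cap B_{2\varrho}\setminus Z)\to0$.

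For $Y\in(G\setminus\cG)\cap B_\varrho$, let $r_Y=\operatorname{dist}(\pi Y,Z)$. Then $r_Y>0$ by \eqref{eq:cone}, and $r_Y\to0$ uniformly. Again by \eqref{eq:cone}, the part of $G\cap B_\varrho$ above the disk of center $\pi Y$ and radius $5r_Y$ lies in a ball of radius $Cr_Y$. So it has area at most $Cr_Y^n$. The disks of radius $r_Y$ miss $Z$, and Vitali's covering lemma gives
\[
 \cH^n((G\setminus\cG)\cap B_\varrho)\le C\cH^n(\Pi\cap B_{2\varrho}\setminus Z)\to0 .
\]

\step3 By Steps 1 and 2 and the monotonicity formula, we can fix $j$, independently of $\sigma,\lambda,X,t$, such that White's theorem applies with $r=\sqrt\tau/2$. The bounds on $\nabla^iA$ follow from \cite{eh}. Only one sheet meets $B_{c\lambda}(X)$, since two would give a density ratio close to $2$.
\end{proof}

\subsection{Passage to the limit}

\begin{prop}[Dissipation at regular points]\label{prop:reg}
For $\lambda\in(0,1)$ and $t\in[\lambda^2,T]$ there are compact sets $\cR_\lambda(t)\subset\T$, forming a Borel subset of spacetime, with the following properties.
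\begin{enumerate}[label=(\alph*)]
\item $|\nabla u(\cdot,t)|\le\lambda$ almost everywhere outside $\cR_\lambda(t)$.
\item Let $x\in\cR_\lambda(t)$ and $s=u(x,t)$. There is a hypersurface $\Gamma$, flat at scale $c_0\lambda$ around $x$, such that in $B_{c_0\lambda}(x)$ we have $u\ge s$ on one side of $\Gamma$ and $u\le s$ on the other. If $|\{u(\cdot,t)=s\}|=0$, then $\Gamma$ is the support of $|\nabla\one_{\Omega^s_t}|$ in this ball, and we denote by $H(x,t)$ its mean curvature at $x$.
\item We have
\[
 \int|\nabla u_0|\,dx\le\int|\nabla u(\cdot,t)|\,dx+\int_{\lambda^2}^t\int_{\cR_\lambda(\tau)}H^2|\nabla u|\,dx\,d\tau+C\lambda^\beta .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Fix a sequence $\sigma\to0$. Let $\cR_\lambda(t)$ be the set of limits, along subsequences, of points $x_\sigma$ with $W(x_\sigma,t)\ge\lambda$. Then (a) is immediate.

\step1 We prove (b). Translate $G_t$ vertically so that the point above $x_\sigma$ has height $0$. By Lemma~\ref{lem:eps}, a subsequence converges smoothly near $(x,0)$. In the limit the last component $N_z=-\sigma/W$ of the normal is nonpositive, and it vanishes at $(x,0)$. So the tangent plane is vertical there, and $A(e_z,\cdot)=-\nabla N_z=0$.

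The slice $\Gamma$ of the limit at height $0$ is therefore flat at scale $c_0\lambda$ around $x$, and its mean curvature at $x$ is the limit of those of $G_t$ above $x_\sigma$. Since $\Gamma$ is the limit of the level sets $\{u^\sigma=u^\sigma(x_\sigma,t)\}$, the inequalities for $u$ follow. If the level set of $u$ is negligible, they identify $\Gamma$, which then does not depend on the subsequence.

\step2 We recall from \cite{es4} that $W\,dx$ converges weakly-$*$ to $|\nabla u|\,dx$ at each time. Let $\phi\ge0$ be smooth and $\nu=\nabla u^\sigma/W$. By Lemma~\ref{lem:unif}(b),
\[
 \int\phi W\le\int\phi\,\nu\cdot\nabla u^\sigma+C_\phi\sigma\le\int\phi|\nabla u|+C_\phi\big(\sigma+\|u^\sigma-u\|_\infty\big).
\]
The opposite inequality in the limit is lower semicontinuity.

\step3 We prove (c). For the smooth flow, $\frac d{dt}\int W=-\int H^2W$. By Lemma~\ref{lem:unif}(b),(c), the times $\tau\le\lambda^2$ contribute at most $C\lambda^2$ to the dissipation. By (d), the set $\{W<\lambda\}$ contributes at most $C\lambda^\beta$.

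At a time $\tau\ge\lambda^2$, the functions $H^2\one_{\{W\ge\lambda\}}$ are bounded by $C\lambda^{-2}$. Their upper limit, as $\sigma\to0$ and $x_\sigma\to x$, is upper semicontinuous and vanishes outside $\cR_\lambda(\tau)$. By Step 1 it equals $H(x,\tau)^2$ at points of $\cR_\lambda(\tau)$ whose level set is negligible, that is, $|\nabla u|\,dx$-almost everywhere on $\cR_\lambda(\tau)$. Step 2 gives
\[
 \limsup_{\sigma\to0}\int_{\{W\ge\lambda\}}H^2W\,dx\le\int_{\cR_\lambda(\tau)}H^2|\nabla u|\,dx ,
\]
and Fatou's lemma concludes the proof.
\end{proof}

\section{Definition and examples of approximate solutions}\label{sec:approx}

In this section we isolate the properties of a scheme that the stability estimate uses, and we verify them for the two schemes of the introduction.

\begin{dfn}[Approximate solution]\label{def:approx}
Let $s\in(0,s_*)$ and $\eta>0$. An \emph{$\eta$-approximate solution at level $s$} consists, for $t\in[0,T]$, of finite measures $\mu_t$ on $\R^n$, Borel fields $S_t:\R^n\to\cS$, functions $\psi_t\in BV(\R^n;[0,1])$ with $|\nabla\psi_t|\le\mu_t$, and an integrable function $D(t)\ge0$, such that:
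\begin{enumerate}[label=(A\arabic*)]
\item for every $t$,\quad $\mu_t(\R^n)+\int_0^tD\le P(\Omega_0^s)+\eta$;
\item for almost every $t$ and every $X\in C_c^2(B_{R+1},\R^n)$,
\[
 -\int\big(2S_t:\nabla X+|X|^2\big)\,d\mu_t\le D(t)+\eta\,(1+\|X\|_{C^2})^2;
\]
\item for every $t$, with $O_t=\{|u(\cdot,t)-s|\ge\eta\}$,\quad $\mu_t(O_t)+\int_{O_t}|\psi_t-\one_{\Omega^s_t}|\,dx\le\eta$.
\end{enumerate}
\end{dfn}

Condition (A2) says, in dual form, that $D$ dominates the integral of the squared mean curvature. An $\eta$-approximate solution is also an $\eta'$-approximate solution for every $\eta'>\eta$.

\subsection{Barriers and confinement}
Condition (A3) is a quantitative avoidance principle. We obtain it from exponential weights built with a quartic sup-convolution, a standard device in error estimates for the level set equation \cite{deck}.

\begin{lemma}[Barriers]\label{lem:barrier}
Let $\delta\in(0,1)$ and $K=\delta^{-5}$. There are smooth positive functions $\zeta_\pm$ on $\R^n\times[0,T]$, independent of $x$ outside $B_C$, such that
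\[
 |\log\zeta_\pm\mp Ku|\le CK\delta,\qquad |\nabla^j\zeta_\pm|\le(CK)^j\zeta_\pm\ \ (j\le3),\qquad \partial_t\zeta_\pm\le S:\nabla^2\zeta_\pm\ \ \text{for all }S\in\cS .
\]
\end{lemma}
\begin{proof}
We construct $\zeta_+$; for $\zeta_-$ use $-u$. Let $g(z)=|z|^4/(4\delta^3)$ and
\[
 v(x,t)=\max_y\,\{u(y,t)-g(x-y)\}.
\]
Then $v$ is $L$-Lipschitz and $0\le v-u\le C\delta$. Let $\psi$ touch $v$ from above at $(x,t)$ with $t>0$, and put $p=\nabla\psi(x,t)$. We claim that, if $S$ is a hyperplane or the identity,
\begin{equation}\label{eq:supconv}
 \partial_t\psi\le S:\nabla^2\psi+K|Sp|^2+15\delta .
\end{equation}
Let $y$ attain the maximum and let $z=x-y$. Near $(x,y,t)$ we have $u(y',t')\le\psi(x',t')+g(x'-y')$, with equality at $(x,y,t)$. In particular $p=-\nabla g(z)$ and $\nabla^2\psi\ge-\nabla^2g(z)$.

If $z=0$, then $\nabla^2\psi\ge0$, and \eqref{eq:visc} with $x'=x$ gives $\partial_t\psi\le0$. So \eqref{eq:supconv} holds.

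Suppose $z\ne0$ and $S$ is a hyperplane. Let $\mathcal O$ be the plane rotation of smallest angle $\vartheta$ taking $p^\perp$ to $S$, so that $\sin\vartheta=|Sp|/|p|$. The choice $x'=x+\mathcal O(y'-y)$ gives a function touching $u$ from above at $(y,t)$. Its gradient is $p$, and its Hessian is
\[
 \mathcal O^T\nabla^2\psi\,\mathcal O+(\mathcal O-I_n)^T\nabla^2g(z)(\mathcal O-I_n).
\]
Since $\|\nabla^2g(z)\|=3|z|^2/\delta^3$ and $2(1-\cos\vartheta)\le2\sin^2\vartheta$, inequality \eqref{eq:visc} gives
\[
 \partial_t\psi\le S:\nabla^2\psi+\frac{6|z|^2}{\delta^3}\frac{|Sp|^2}{|p|^2}.
\]
This also holds for $S=I_n$: take $\mathcal O=I_n$ and use $\nabla^2\psi\ge-\nabla^2g(z)$. Now $|p|=|z|^3/\delta^3$. So the last term is at most $K|Sp|^2$ if $|z|^4\ge6\delta^8$, and at most $15\delta$ otherwise. This proves \eqref{eq:supconv}.

Hence $e^{K(v-15\delta t)}$ is a viscosity subsolution of $\partial_t\zeta=S:\nabla^2\zeta$ for each such $S$. These equations are linear with constant coefficients, so it is also a distributional subsolution \cite{ishii}. Let $\zeta_+$ be its convolution with a spacetime mollifier of radius $1/K$ that averages over later times. The inequality for $\zeta_+$ extends to $\cS$ by linearity in $S$. The other two bounds hold because $Kv$ varies by at most $C$ on balls of radius $1/K$.
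\end{proof}

\begin{lemma}[Confinement]\label{lem:conf}
Let $\delta$ be small, $m\in\{1,2\}$ and $\phi_\pm=(e^{\mp Ks}\zeta_\pm)^m$. Suppose that $|\nabla\psi_t|\le\mu_t$, that $t\mapsto\psi_t$ is continuous in $L^1_{loc}$, and that $\psi_0\ge\frac12$ on $\Omega_0^s$ and $\psi_0\le\frac12$ elsewhere. Suppose also that for all $t$,
\[
 \mu_t(\phi_\pm(\cdot,t))\le Ce^{CK\delta},\qquad \psi_t(1-\psi_t)\,dx\le C\delta\,\mu_t .
\]
Then (A3) holds with $\eta=C'\delta$.
\end{lemma}
\begin{proof}
For $C_1$ large, Chebyshev's inequality gives $\mu_t(\{|u-s|\ge C_1\delta\})\le Ce^{-K\delta}=Ce^{-\delta^{-4}}$. For every ball $B$ of radius $\delta$, the Poincar\'e inequality and the last assumption give
\begin{equation}\label{eq:poinc}
 \min\Big(\int_B\psi_t,\int_B(1-\psi_t)\Big)\le C\delta\,\mu_t(B).
\end{equation}
Hence, on the set $\{|u-s|>(C_1+L)\delta\}$, the mean of $\psi_t$ over $B_\delta(x)$ is below $\frac14$ or above $\frac34$. This mean is continuous in $(x,t)$. By Lemma~\ref{lem:comp} and the assumption on $\psi_0$, it is above $\frac34$ exactly when $u(x,t)>s$. Summing \eqref{eq:poinc} over a cover of $O_t$ with bounded overlap gives (A3).
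\end{proof}

\subsection{Approximate mean curvature flows}
The weights $\phi_\pm$ are exponentially large, so we need a version of the estimates of \cite[\S5]{kt} in which the errors are relative to the weight. A limiting form of the inequality appears in \cite{sag}. Throughout this subsection $\exp(-\e^{-1/4})\le\vs\le\e$ and $\ell=|\log\vs|$.

\begin{lemma}[Weighted mass inequality]\label{lem:weighted}
Let $V$ be a compactly supported varifold of mass at most $C$. Let $\phi>0$ be smooth, constant outside $B_C$, and satisfy $|\nabla^j\phi|\le K_1^j\phi$ for $j\le3$, where $1\le K_1\le\ell^{1/10}$. Then, for $\e$ small,
\[
 \delta(V,\phi)(h)\le\int\Big(-S:\nabla^2\phi+\frac{|S\nabla\phi|^2}{2\phi}+\phi\Big)dV+CK_1^2\,\vs\sup\phi .
\]
\end{lemma}
\begin{proof}
Let $D_\phi=\int\phi\rho|\tilde h|^2dy$ and $\vartheta=\e^{1/4}K_1^3$, so that $\vartheta\le\ell^{-7/10}$. With $z=x-y$,
\[
 \delta(V,\phi)(h)=\int\tilde h(y)\cdot U(y)\,dy,\qquad U(y)=\int\big[\phi(x)S\nabla\Phi(z)+\Phi(z)\nabla\phi(x)\big]dV(x,S).
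\]

\step1 We claim that
\begin{equation}\label{eq:U}
 U=\phi J+\e^2\sum_i\partial_i\phi\,\partial_iJ+(\rho-\vs)\nabla\phi-\int\Phi(z)S\nabla\phi(x)\,dV+U',\qquad |U'|\le C\vartheta\,\phi\rho\,\one_{B_{C+1}} .
\end{equation}
Outside $B_{C+1}$ this is clear, since $\phi$ is constant on $B_1(y)$.

For $\e^{3/4}\le|z|\le1$, the kernel and its first two derivatives are at most $C\e^{-n-4}e^{-\e^{-1/2}/2}\le\vs^2$, and $\phi(x)\le e^{K_1}\phi(y)\le\vs^{-1/2}\phi(y)$. So in every term this range contributes at most $C\vartheta\vs\phi(y)\le C\vartheta\phi\rho$.

For $|z|\le\e^{3/4}$, the kernel is a Gaussian. Hence
\[
 |\nabla\Phi|=|z|\Phi/\e^2,\qquad z_i\nabla\Phi=-\e^2\nabla\partial_i\Phi-\Phi e_i .
\]
Write $\phi(x)=\phi(y)+\nabla\phi(y)\cdot z+O(K_1^2|z|^2\phi(y))$ and $\nabla\phi(x)=\nabla\phi(y)+O(K_1^2|z|\phi(y))$. The remainders contribute at most $CK_1^2\e^{1/4}\phi\rho$, because $|z|^3/\e^2\le\e^{1/4}$. Since $\partial_iJ=-\int S\nabla\partial_i\Phi(z)\,dV$, we obtain \eqref{eq:U}.

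The same splitting gives
\[
 \e^2|\nabla\rho|\le C\e^{3/4}\rho,\qquad \Phi*(\phi\|V\|)\le(1+C\vartheta)\phi\rho,\qquad |\Phi*\nabla^j\phi-\nabla^j\phi|\le C\vartheta\phi\quad(j=0,2).
\]

\step2 We integrate \eqref{eq:U} against $\tilde h=-J/\rho$. The first term gives $-D_\phi$. The second gives
\[
 -\frac{\e^2}2\int\frac{\nabla\phi\cdot\nabla|J|^2}\rho=\frac{\e^2}2\int\rho|\tilde h|^2\big(\Delta\phi-\nabla\phi\cdot\nabla\log\rho\big)\le C\vartheta D_\phi .
\]
The third gives
\[
 -\delta V(\Phi*\nabla\phi)-\vs\int\tilde h\cdot\nabla\phi\le-\int S:\nabla^2\phi\,dV+C\vartheta\|V\|(\phi)+\tfrac14D_\phi+CK_1^2\vs\sup\phi .
\]
By Young's inequality, the fourth gives at most $\frac12(1+C\vartheta)D_\phi+\int|S\nabla\phi|^2/(2\phi)\,dV$. The last gives at most $C\vartheta\big(D_\phi+\|V\|(\phi)+\vs\sup\phi\big)$. The total coefficient of $D_\phi$ is $-\frac14+C\vartheta<0$, and the lemma follows.
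\end{proof}

\begin{prop}\label{prop:blms}
For $\e$ small and every $s\in(0,s_*)$, the flow $V^s_\e(t)=\bv(E_t)$ is an $\eta$-approximate solution at level $s$, with $\eta=C\ell^{-1/60}$, $\mu_t=\|V_\e^s(t)\|$, $S_t$ the tangent plane and $\psi_t=\one_{E_t}$.
\end{prop}
\begin{proof}
Let $D=\int\rho|\tilde h|^2$. Then (A1) is \eqref{eq:massid}. For (A2), note that
\[
 D\ge\int\rho\,(2\tilde h\cdot X-|X|^2)=-2\delta V(\Phi*X)-\int\Phi*|X|^2\,d\mu_t-\vs\int|X|^2dy .
\]
Removing the convolutions and the last term costs at most $C\e(1+\|X\|_{C^2})^2$.

For (A3), take $\delta=\ell^{-1/60}$, so that $K=\ell^{1/12}$, and let $\phi=(e^{\mp Ks}\zeta_\pm)^2$. Lemma~\ref{lem:weighted} applies with $K_1=CK$. For every hyperplane $S$,
\[
 \partial_t\phi-S:\nabla^2\phi+\frac{|S\nabla\phi|^2}{2\phi}=\frac{2\phi}{\zeta_\pm}\big(\partial_t\zeta_\pm-S:\nabla^2\zeta_\pm\big)\le0 .
\]
Moreover $K^2\vs\sup\phi\le K^2e^{CK-\ell}\le1$. So $\frac d{dt}\mu_t(\phi)\le\mu_t(\phi)+C$. Since $u_0=s$ on the support of $\mu_0$, we get $\mu_t(\phi)\le Ce^{CK\delta}$, and Lemma~\ref{lem:conf} applies.
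\end{proof}

\begin{remk}
The constant $\vs$ acts as a drag, which can leave a mass of order $\vs$ behind the moving surface. The weights must then stay below $1/\vs$, which forces $K\le C\ell$. This is why our rate depends on $|\log\vs|$.
\end{remk}

\subsection{The Allen--Cahn equation}

\begin{prop}\label{prop:AC}
Let $\varphi$ solve \eqref{eq:AC} and let $\mathsf e=\frac\e2|\nabla\varphi|^2+\frac1\e\cW(\varphi)$. For $\e$ small,
\[
 \mu_t=\mathsf e\,dx,\qquad S_t=I_n-\frac{\e\nabla\varphi\otimes\nabla\varphi}{\mathsf e},\qquad \psi_t=3\varphi^2-2\varphi^3,\qquad D=\int\e(\partial_t\varphi)^2dx
\]
define a $C\e^{1/5}$-approximate solution at level $s$.
\end{prop}
\begin{proof}
We have $0<\varphi<1$, with exponential decay at infinity. The inequality $\frac\e2|\nabla\varphi|^2\le\frac1\e\cW(\varphi)$ holds initially and is preserved \cite[\S4]{ilm93}. Thus $\e|\nabla\varphi|^2\le\mathsf e$ and $S_t\in\cS$. Also $|\nabla\psi_t|=\sqrt{2\cW}\,|\nabla\varphi|\le\mathsf e$ and $\psi_t(1-\psi_t)\le\cW(\varphi)\le\e\mathsf e$. The equation gives
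\[
 \mdiv(\mathsf eS_t)=-\e\,\partial_t\varphi\,\nabla\varphi,\qquad \partial_t\mathsf e=\mdiv(\e\,\partial_t\varphi\,\nabla\varphi)-\e(\partial_t\varphi)^2 .
\]
The first identity and Young's inequality give (A2). The second gives (A1), because $\mu_0(\R^n)\le P(\Omega_0^s)+C\e$ by the coarea formula. Together they give
\[
 \frac d{dt}\mu_t(\zeta_\pm)\le\int(\partial_t\zeta_\pm-S_t:\nabla^2\zeta_\pm)\,d\mu_t\le0 .
\]
Take $\delta=(L\e)^{1/5}$, so that $KL=1/\e$. At $t=0$ we have $\mathsf e\le C\e^{-1}e^{-12|\sd_s|/\e}$ and $e^{\mp Ks}\zeta_\pm\le e^{CK\delta+|\sd_s|/\e}$. Hence Lemma~\ref{lem:conf} applies with $m=1$.
\end{proof}

\section{Stability and convergence through singularities}\label{sec:stab}

We measure the error of an approximate solution at level $s$ by
\[
 \Err(t)=(\mu_t-|\nabla\psi_t|)(\R^n)+\dBL\big(\bv(\psi_t),\bv(\Omega^s_t)\big).
\]

\begin{theo}[Stability]\label{thm:stab}
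Let $\gamma_0=\beta/(152n)$. For every small $\eta$ there is a measurable function $\omega_\eta(s,t)\in[0,\infty]$, depending only on $u$ and $\eta$, with the following property. For every $t\in[\eta^{\gamma_0},T]$,
\[
 \int_I\omega_\eta(s,t)\,ds\le C\eta^{\gamma_0},
\]
and every $\eta$-approximate solution at a level $s\in I$ satisfies $\Err(t)\le\omega_\eta(s,t)$.
\end{theo}

The proof has two parts. We first bound the dissipation $D$ from below, by trapping the approximate solution between the levels $s\pm\eta$. We then turn the resulting upper bound on the mass into a bound on the varifold.

We fix the parameters
\[
 \lambda=\eta^{1/(76n)},\qquad r=c_0\lambda^3/100,\qquad \kappa=\eta^{1/(2n)}=\lambda^{38},\qquad \mathcal J=(2\eta,s_*-2\eta).
\]
For $t\ge\lambda^2$ and $\lambda'\in\{\lambda,\lambda^3\}$, we define
\[
 \vol(s,t)=|\{|u(\cdot,t)-s|\le\eta\}|,\qquad q_{\lambda'}(s,t)=\cH^{n-1}\big(\{u(\cdot,t)=s\}\setminus\cR_{\lambda'}(t)\big),
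\]
\[
 \cD(s,t)=\int_{\{u(\cdot,t)=s\}\cap\cR_\lambda(t)}H^2\,d\cH^{n-1}.
\]
By Fubini's theorem, the coarea formula and Proposition~\ref{prop:reg}(a),
\begin{equation}\label{eq:avg}
 \int_{\mathcal J}\vol(s,t)\,ds\le C\eta,\qquad \int_0^{s_*}q_{\lambda'}(s,t)\,ds\le C\lambda' .
\end{equation}
We call a level \emph{good at time $t$} if its level set has finite $\cH^{n-1}$ measure. Almost every level is good. For a good level, Proposition~\ref{prop:reg}(b) and a covering of $B_R$ give
\begin{equation}\label{eq:crude}
 \cH^{n-1}\big(\{u(\cdot,t)=s\}\cap\cR_\lambda(t)\big)\le C\lambda^{-1},\qquad \cD(s,t)\le C\lambda^{-3}.
\end{equation}
Finally, (A3) implies
\begin{equation}\label{eq:L1}
 \|\psi_t-\one_{\Omega^{s'}_t}\|_{L^1}\le\eta+\vol(s,t)\qquad\text{for }s'\in\{s,s+\eta\}.
\end{equation}

\subsection{A lower bound on the dissipation}

\begin{prop}\label{prop:diss}
Consider an $\eta$-approximate solution at a level $s\in\mathcal J$. Let $t\ge\lambda^2$ be a time at which (A2) holds and the levels $s\pm\eta$ are good. Then
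\[
 D(t)\ge\cD(s+\eta,t)-\mathfrak e(s,t),\qquad \mathfrak e(s,t)=C\Big(\lambda+\frac{q_{\lambda^3}(s-\eta,t)}{\lambda^2}+\frac{\vol(s,t)}{\lambda^3\sqrt\eta}\Big).
\]
Moreover $\int_{\mathcal J}\mathfrak e(s,t)\,ds\le C\lambda$.
\end{prop}
\begin{proof}
The last claim follows from \eqref{eq:avg}. We omit $t$. By \eqref{eq:crude} we may assume that $\vol(s)\le\sqrt\eta=\kappa^n$. Put $\Omega^\pm=\Omega^{s\pm\eta}$, so that $\Omega^+\subset\Omega^-$ and $|\Omega^-\setminus\Omega^+|\le\kappa^n$. Note that $\kappa\ll r$.

\step1 We trap the region $\{|u-s|<\eta\}$. Let $\Gamma=\{u=s+\eta\}\cap\cR_\lambda$. Let $\Gamma'$ be the set of points of $\Gamma$ within distance $r$ of $\{u=s-\eta\}\cap\cR_{\lambda^3}$.

For $x\in\Gamma$, the set $\Omega^+$ fills about half of $B_r(x)$, and so does $\Omega^-$. By the relative isoperimetric inequality, the level set $\{u=s-\eta\}$ has area at least $cr^{n-1}$ in $B_r(x)$. If $x\notin\Gamma'$, all this area is counted in $q_{\lambda^3}(s-\eta)$. Vitali's covering lemma gives
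\begin{equation}\label{eq:lost}
 \cH^{n-1}(\Gamma\setminus\Gamma')\le Cq_{\lambda^3}(s-\eta).
\end{equation}

Let $\sd$ be the signed distance to the support of $|\nabla\one_{\Omega^+}|$, positive on the side of $\Omega^+$. By Proposition~\ref{prop:reg}(b), it satisfies $|\nabla^j\sd|\le Cr^{1-j}$, $1\le j\le4$, within distance $10r$ of $\Gamma$. We claim that
\begin{equation}\label{eq:trap}
 |\sd(y)|\le C\kappa\qquad\text{if }\operatorname{dist}(y,\Gamma')\le2r\text{ and }|u(y)-s|<\eta .
\end{equation}
Indeed, $u(y)<s+\eta$ forces $\sd(y)\le0$. So the ball $B$ of center $y$ and radius $\min(|\sd(y)|,r)$ misses $\Omega^+$. In $B_{10r}(y)$, the set $\Omega^-$ is, up to a null set, one side of a flat graph. Since $u(y)>s-\eta$, the point $y$ lies on that side. Hence $c|B|\le|\Omega^-\setminus\Omega^+|\le\kappa^n$, which gives \eqref{eq:trap}.

\step2 We test (A2). Let $\chi\in[0,1]$ be equal to $1$ on $\Gamma'$, supported within distance $2r$ of $\Gamma'$, and satisfy $|\nabla^j\chi|\le Cr^{-j}$ for $j\le 2$. Put $\xi=\nabla\sd$, $\sH=-\Delta\sd$ and
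\[
 X=\chi^2\big(\sH-\kappa^{-1/2}\sd\big)\xi,\qquad\text{so that}\quad \|X\|_{C^2}\le C\kappa^{-1/2}r^{-3}.
\]
Let $S\in\cS$ and $\tau=\xi\cdot S\xi\in[0,1]$. The nonnegative matrix $I_n-S$ has trace at most $\tau$ on $\xi^\perp$, and $\nabla\xi$ is symmetric with $\xi$ in its kernel. Hence $|S:\nabla\xi+\sH|\le C\tau/r$. Also $|\xi\cdot SY|\le\sqrt\tau\,|Y|$ for every vector $Y$. At the points described in \eqref{eq:trap} we therefore have
\[
 -S:\nabla X\ge\chi^2\sH^2+\kappa^{-1/2}\chi^2\tau-Cr^{-2}\chi\sqrt\tau-C\kappa^{1/2}r^{-1}\ge\chi^2\sH^2-C\kappa^{1/2}r^{-4},
\]
and $|X|^2\le\chi^2\sH^2+C\kappa^{1/2}r^{-1}$.

The rest of the support of $\chi$ has $\mu$-measure at most $\eta$ by (A3). The total mass is bounded by (A1). Since $\eta\kappa^{-1}\le\kappa^{1/2}$ and $\kappa^{1/2}r^{-6}\le C\lambda$, condition (A2) yields
\[
 D\ge\int\chi^2\sH^2\,d\mu-C\lambda .
\]

\step3 We use $\mu\ge|\nabla\psi|$, integrate by parts, and apply \eqref{eq:L1}:
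\[
 \int\chi^2\sH^2d\mu\ge\int\chi^2\sH^2\xi\cdot d\nabla\psi\ge\int\chi^2\sH^2\xi\cdot d\nabla\one_{\Omega^+}-Cr^{-3}\sqrt\eta\ge\int_{\Gamma'}H^2d\cH^{n-1}-C\lambda .
\]
Since $H^2\le C\lambda^{-2}$ on $\Gamma$, inequality \eqref{eq:lost} completes the proof.
\end{proof}

\subsection{Proof of the stability estimate}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $t\ge\eta^{\gamma_0}$, so that $t\ge\lambda^2$. Almost every $s\in\mathcal J$ is good at time $t$ and is such that $s\pm\eta$ are good at almost every time. For the other values of $s$ we set $\omega_\eta(s,t)=\infty$.

\step1 We bound the mass. By (A1) and Proposition~\ref{prop:diss},
\[
 \mu_t(\R^n)\le m(s,t):=P(\Omega^s_0)+\eta-\int_{\lambda^2}^t\big(\cD(s+\eta,\tau)-\mathfrak e(s,\tau)\big)\,d\tau .
\]
We integrate over $s\in\mathcal J$ and use the coarea formula. The levels omitted near $0$ and $s_*$ have total length $O(\eta)$, so by \eqref{eq:avg} and \eqref{eq:crude} they cost at most $C\lambda$. Proposition~\ref{prop:reg}(c) then gives
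\begin{equation}\label{eq:mass}
 \int_{\mathcal J}\big(m(s,t)-P(\Omega^s_t)\big)\,ds\le C\lambda^\beta .
\end{equation}

\step2 We introduce a relative entropy, as in \cite{fhls}. Let $\Omega=\Omega^s_t$ and $\Gamma=\{u(\cdot,t)=s\}\cap\cR_\lambda(t)$. Let $\chi\in[0,1]$ be equal to $1$ on $\Gamma$, supported within distance $2r$ of $\Gamma$, with $|\nabla\chi|\le C/r$. Let $\xi$ be the gradient of the signed distance to the support of $|\nabla\one_\Omega|$. Write $\nabla\psi_t=\nu|\nabla\psi_t|$ and
\[
 \cE=\mu_t(\R^n)-\int\chi\xi\cdot d\nabla\psi_t=(\mu_t-|\nabla\psi_t|)(\R^n)+\int(1-\chi\xi\cdot\nu)\,d|\nabla\psi_t|\ \ge0 .
\]
Put $\mathfrak b(s,t)=q_\lambda(s,t)+r^{-1}(\eta+\vol(s,t))$. Integrating by parts and using \eqref{eq:L1}, we get
\[
 \cE\le\overline\cE(s,t):=m(s,t)-P(\Omega^s_t)+C\mathfrak b(s,t).
\]
The function $\overline\cE$ depends only on $u$ and $\eta$. It is nonnegative for almost every $s\in\mathcal J$, because an $\eta$-approximate solution exists at every level by Proposition~\ref{prop:blms}. By \eqref{eq:avg} and \eqref{eq:mass},
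\[
 \int_{\mathcal J}\big(\overline\cE+\mathfrak b\big)\,ds\le C\lambda^\beta .
\]

\step3 We compare the varifolds. Let $\phi(x,S)$ be $1$-Lipschitz with $|\phi|\le1$. The field $Y=\chi\,\phi(x,\xi^\perp)\,\xi$ is $C/r$-Lipschitz. We have
\[
 |\phi(x,\nu^\perp)-Y\cdot\nu|\le(1-\chi\xi\cdot\nu)+\chi|\nu-\xi|,\qquad \chi|\nu-\xi|^2\le2(1-\chi\xi\cdot\nu).
\]
Hence $|\bv(\psi_t)(\phi)-\int Y\cdot d\nabla\psi_t|\le\cE+C\sqrt\cE$. On $\Gamma$ we have $\chi=1$ and $\xi$ is the normal to $\Omega$, so $|\bv(\Omega)(\phi)-\int Y\cdot d\nabla\one_\Omega|\le2q_\lambda(s,t)$. By \eqref{eq:L1}, the two fluxes of $Y$ differ by at most $C\mathfrak b$. Therefore
\[
 \Err(t)\le\omega_\eta(s,t):=C\Big(\overline\cE+\sqrt{\overline\cE}+\mathfrak b\Big).
\]
By Step 2 and the Cauchy--Schwarz inequality, $\int_I\omega_\eta\,ds\le C\lambda^{\beta/2}=C\eta^{\gamma_0}$.
\end{proof}

\subsection{Convergence of the schemes}

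\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:AC}]
For the approximate mean curvature flows, $\Err(t)=\dBL(V^s_\e(t),\bv(\Omega^s_t))$. For the Allen--Cahn equation, $\Err(t)\ge\dBL(\mu^s_\e(t),\cH^{n-1}\res\partial^*\Omega_t^s)$. So (i) follows from Theorem~\ref{thm:stab} and Propositions~\ref{prop:blms} and~\ref{prop:AC}, for any $\gamma<\gamma_0/60$.

For (ii), extend $\omega_\eta$ to $t<\eta^{\gamma_0}$ by $C+P(\Omega^s_t)$, which bounds $\Err(t)$ by (A1). Then $\int_I\int_0^T\omega_\eta\,dt\,ds\le C\eta^{\gamma_0}$. Taking $\eta_i=2^{-i}$ and summing over large $i$, we find that for almost every $s\in I$,
\[
 \sum_i\eta_i^{-\gamma_0/2}\int_0^T\omega_{\eta_i}(s,t)\,dt<\infty .
\]
An $\eta$-approximate solution is an $\eta_i$-approximate solution for the $i$ with $\eta\le\eta_i<2\eta$. So, for such $s$, every $\eta$-approximate solution at level $s$ satisfies $\int_0^T\Err(t)\,dt\le C_s\eta^{\gamma_0/2}$. Both theorems follow with $\gamma=\gamma_0/120$.
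\end{proof}

\begin{cor}[Point clouds]\label{cor:cloud}
Let $\vs=\e$. For almost every $s\in I$ the following holds. Let $P_\e$ be point cloud varifolds and $\mathcal T_\e$ subdivisions of $[0,1]$, such that both $\dBL(P_\e,\bv(\Omega^s_0))$ and the step of $\mathcal T_\e$ are at most $\exp(-\e^{-n-8})$. Then, for $\e$ small, the time-discrete flow $P_\e(t)$ of \cite[Definition 3.6]{blms} satisfies
\[
 \int_0^1\dBL\big(P_\e(t),\bv(\Omega^s_t)\big)\,dt\le C_s|\log\e|^{-\gamma}.
\]
\end{cor}
\begin{proof}
By \cite[Corollary 3.18 and Theorem 4.1]{blms}, if the initial distance and the time step are at most $\theta$, then
\[
 \dBL(P_\e(t),V^s_\e(t))\le C\theta\,\e^{-n-11}\exp(C\e^{-n-7})\qquad\text{on }[0,1].
\]
For $\theta=\exp(-\e^{-n-8})$ this is smaller than $\e$, and Theorem~\ref{thm:main}(ii) applies.
\end{proof}

\begin{remk}
The exponentially fine sampling in Corollary~\ref{cor:cloud} is inherited from the stability estimate of \cite{blms}. We do not prove that polynomially many points suffice past singularities.
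\end{remk}

\appendix
\section{The two-point computation}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Reversing $N$ exchanges $k_+$ and $k_-$, so we only treat $k=k_+$. Put $B=kI_n-A$. Then $0\le B\le2\Lambda$. Since $k>0$ at the point $X$ under consideration, either the supremum defining $k$ is attained at some $Y\ne X$, or $k$ is the largest eigenvalue of $A$.

\step1 Suppose that the supremum is attained at $Y\ne X$. The function
\[
 Z(X,Y,t)=\langle Y-X,N(X)\rangle-\tfrac12k(X,t)|Y-X|^2
\]
is nonpositive and vanishes at our point. Let $d=|Y-X|$, let $\xi$ be the tangential part of $Y-X$ at $X$, and let $\zeta=2\xi/d^2$. Then $\langle Y-X,N\rangle=kd^2/2$, so
\[
 2/d^2=\tfrac12\big(k^2+|\zeta|^2\big).
\]
The condition $\nabla_XZ=0$ reads $\nabla k=B\zeta$. The condition $\nabla_YZ=0$ says that $N'=N-k(Y-X)$ is normal to $G_t$ at $Y$. This vector is the image of $N$ under the reflection exchanging $X$ and $Y$.

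Choose orthonormal frames at $X$ and $Y$ that correspond under this reflection. Let $A'$ be the second fundamental form at $Y$ with respect to $N'$, and $B'=kI_n-A'$. Using $\partial_tN=-\nabla H$, the Codazzi equations and $\nabla k=B\zeta$, we find
\[
 \nabla^2_{XX}Z=-B+\tfrac{d^2}2\mathsf R,\qquad \nabla^2_{XY}Z=B,\qquad \nabla^2_{YY}Z=-B',
\]
\[
 0=\partial_tZ=\tr(B-B')+\tfrac{d^2}2\big(k^2H-\nabla_\zeta H-\partial_tk\big),
\]
where
\[
 \mathsf R=-\nabla_\zeta A+kAB+\nabla k\otimes\zeta+\zeta\otimes\nabla k-\nabla^2k .
\]
The Hessian of $Z$ is nonpositive. That is, for all vectors $v,v'$,
\[
 \tfrac{d^2}2\mathsf R(v,v)\le B(v-v',v-v')+(B'-B)(v',v').
\]
Let $F=\theta A/k$ and $E=\sqrt{I_n+F}-I_n$. Take $v'=e_i$ and $v=(I_n+E)e_i$, and sum over $i$. We use $\partial_tZ=0$ to eliminate $\tr(B'-B)$, together with
\[
 \tr\mathsf R=-\nabla_\zeta H+k^2H-k|A|^2+2B(\zeta,\zeta)-\Delta k .
\]
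This gives
\begin{multline*}
 \partial_tk\le(I_n+F):\nabla^2k+|A|^2k-2B(\zeta,\zeta)-kF:AB\\
 +F:\nabla_\zeta A-2F(\nabla k,\zeta)+\tfrac12\big(k^2+|\zeta|^2\big)\tr(EBE).
\end{multline*}
Since $0\le B\le2\Lambda$, we have $2B(\zeta,\zeta)\ge|B\zeta|^2/\Lambda=|\nabla k|^2/\Lambda$. This settles the case $\theta=0$.

If $\theta>0$, then $k/2\le B\le3k/2$ and $|\zeta|\le2|\nabla k|/k$. The matrices $A,B,E,F$ commute, and $E^2\le F^2$. Hence
\[
 -kF:AB+\tfrac12k^2\tr(EBE)\le\big(-\theta+\tfrac12\theta^2\big)\tr(A^2B)\le-\tfrac\theta4k|A|^2 .
\]
The remaining terms are at most $C\theta(|\nabla k|^2+|\nabla A|^2)/k$.

\step2 Suppose that $k$ is the largest eigenvalue of $A$, with unit eigenvector $e_1$. Then $\theta=0$. Along the geodesic with initial velocity $e_1$, at arclength $\varrho$, the quotient defining $k$ equals $k+\frac\varrho3\nabla_1A_{11}+O(\varrho^2)$. It is at most $k$, so $\nabla_1A_{11}=0$.

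The tensor $B$ is nonnegative near our point, and $Be_1=0$ at that point. The first order conditions give $\nabla k=\nabla A_{11}$ and $\partial_tk=\partial_tA_{11}$. In particular $\nabla_1k=0$.

Let $\zeta=\nabla k/(2\Lambda)$. In normal coordinates and a radially parallel frame, consider the field $v=e_1+x_1\zeta$. The function $B(v,v)$ has a minimum at our point, so
\[
 0\le\Delta k-\Delta A_{11}+4(\nabla_1B)(e_1,\zeta)+2B(\zeta,\zeta).
\]
By the Codazzi equations, $(\nabla_1B)(e_1,\zeta)=-\nabla_\zeta A_{11}=-\nabla k\cdot\zeta$. Since $B\le2\Lambda$, we obtain $\Delta A_{11}\le\Delta k-|\nabla k|^2/\Lambda$. Finally, \eqref{eq:simons} gives
\[
 \partial_tk=\Delta A_{11}+|A|^2k\le\Delta k+|A|^2k-\frac{|\nabla k|^2}\Lambda . \qedhere
\]
\end{proof}

\end{document}
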